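\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\Lie}{\mathcal L}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Regularity of Einstein Metrics along a Cone Edge}
\author{Claude}
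\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an Einstein metric with a H\"older continuous cone singularity of angle $2\pi\beta$ in codimension two has a complete asymptotic expansion at the edge, without logarithms, whenever $\beta$ is not an integer. The metric induced on the edge is real analytic, and the leading extrinsic curvature term is trace free. No K\"ahler structure or symmetry is assumed, the dimension is any $n\geq3$, and the angle may exceed $2\pi$. The theorem fails for every integer $\beta$.
\end{abstract}

\section{Introduction}\label{sect1}

DeTurck and Kazdan \cite{DK} showed in 1981 that Einstein metrics are real analytic in harmonic coordinates. Many Einstein metrics of current interest, however, have a cone singularity along a submanifold of codimension two. They include hyperbolic cone manifolds, the conical K\"ahler--Einstein metrics of \cite{Do,JMR}, and the metrics through which Lewkowycz and Maldacena \cite{LM} compute gravitational entropy. A survey of singular Einstein metrics is given in \cite{Ma}.

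Let $n=m+2\geq3$. On $\R^n=\R^2\times\R^m$ we use polar coordinates $(r,\theta)$ in the first factor and coordinates $y$ in the second. The \emph{edge} is $\Sigma=\{r=0\}$. For $\beta>0$, the flat cone of angle $2\pi\beta$ and its standard orthonormal frame are
\begin{equation}\label{model}
g_\beta=dr^2+\beta^2r^2d\theta^2+|dy|^2,\qquad e_1=\p_r,\quad e_2=\frac1{\beta r}\p_\theta,\quad e_{2+i}=\p_{y^i}.
\end{equation}
Let $\cS$ be the space of symmetric matrices $\diag(a,a,\gamma)$, where $a\in\R$ and $\gamma$ is $m\times m$. Let $U\subset\R^n$ be open and let $g$ be a smooth metric on $U\setminus\Sigma$. We call $g$ a \emph{H\"older cone metric of angle $2\pi\beta$} if the matrix
$$G=\big(g(e_\mu,e_\nu)\big)$$
extends to a positive definite, H\"older continuous function on $U$ whose values on $\Sigma$ lie in $\cS$. Any positive H\"older exponent is allowed. This is the Riemannian version of the class of K\"ahler metrics used by Donaldson \cite{Do}.

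The problem studied here is the regularity of such a metric at the edge when
\begin{equation}\label{einstein}
\Ric_g=\lambda g\quad\text{on }U\setminus\Sigma.
\end{equation}
Is the metric smooth in the directions of $\Sigma$, and does it have an asymptotic expansion in the normal directions?

For K\"ahler metrics with $\beta<1$ the answer is known. Jeffres, Mazzeo and Rubinstein \cite{JMR} obtained an expansion in terms $r^{j+k/\beta}(\log r)^l$. Yin and Zheng \cite{YZ} reduced the list of possible terms, still allowing logarithms. In this setting the H\"older condition follows from uniform equivalence to the model; see Chen--Wang \cite{CW}, Guenancia--P\u aun \cite{GP} and the appendix of de Borbon \cite{dB}. These arguments concern a scalar Monge--Amp\`ere equation. The complex structure supplies the coordinates, and the edge is an analytic subvariety from the start.

For general Einstein metrics, regularity has usually been part of the definition. Atiyah and LeBrun \cite{AL} assume that
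\begin{equation}\label{AL}
g=dr^2+\beta^2r^2(d\theta+A_i(y)dy^i)^2+\gamma_{ij}(y)dy^idy^j+r^{1+\varepsilon}k,
\end{equation}
where $A$ and $\gamma$ are smooth and $k$ has continuous derivatives of all orders in $r\p_r$, $\p_\theta$ and $\p_y$. Dong and Marolf \cite[Appendix A]{DM} work with formal series in $r^2$ and $r^{1/\beta}e^{\pm i\theta}$. Within that ansatz they find an analogue of the minimal surface equation for the edge, extending the argument of \cite{LM}. Broder and Lafuente \cite{BL} establish regularity in a framework for conical Einstein four-manifolds with torus symmetry. The removability theorems of Antonelli and Sz\'ekelyhidi \cite{AS} concern singular sets of codimension greater than two.

Our result requires neither a complex structure nor a symmetry. Put
$$z=r^{1/\beta}e^{i\theta},\qquad t=r^2 .$$

\begin{theo}\label{main}
Let $\beta>0$, $\beta\notin\Z$, and let $g$ be a H\"older cone metric of angle $2\pi\beta$ satisfying \eqref{einstein}. Near each point of $U\cap\Sigma$ there is a bi-Lipschitz change of coordinates, preserving $\Sigma$ and smooth away from it, after which
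\begin{equation}\label{fermi}
g=dr^2+\beta^2r^2f^2d\theta^2+h_{ij}\,(dy^i+\beta r^2b^i\,d\theta)(dy^j+\beta r^2b^j\,d\theta),
\end{equation}
and $f$, $b^i$, $h_{ij}$ are $C^\infty$ functions of $(y,z,t)\in\R^m\times\mathbb C\times\R$. Moreover,
\begin{equation}\label{leading}
f=1+O(t+|z|^2),\qquad h=\gamma(y)+\re\big(zK(y)\big)+O(t+|z|^2),
\end{equation}
where $\gamma$ is a real analytic metric on $\Sigma$ and the Taylor coefficient $K$ satisfies $\tr_\gamma K=0$.
\end{theo}

\begin{coro}\label{cor}
Under the same assumptions $|\Rm_g|=O(1+r^{1/\beta-2})$. If $\beta<1$, then $g$ has the form \eqref{AL} near each point of the edge, for every $0<\varepsilon<\min(1,1/\beta-1)$. In this case the curvature is locally bounded if and only if $\beta\leq\frac12$ or $K\equiv0$.
\end{coro}

\begin{rema}
No integer $\beta$ can be included in Theorem \ref{main}. Let $n\geq4$. Take a smooth submanifold of codimension two in Euclidean space whose induced metric is flat on an open set, but is not flat in any neighbourhood of some boundary point of that set. Write the Euclidean metric in tubular coordinates and pull it back by $\theta\mapsto\beta\theta$. The result is a flat H\"older cone metric of angle $2\pi\beta$ whose edge metric is not analytic in any coordinates.

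We do not claim that the Taylor series in $(z,t)$ converges.
\end{rema}

Thus the type of series postulated in \cite{DM} describes every H\"older solution with $\beta\notin\Z$. For angles below $2\pi$, the regularity assumed in \cite{AL} follows from the Einstein equation. The main difficulty is that the edge is a free boundary. Its metric is initially only H\"older continuous, and it is not known to have a tubular neighbourhood. The edge is forced to be regular by the holonomy around it, a rotation which fixes no nonzero normal vector when $\beta\notin\Z$.

The paper is arranged as follows. In Section \ref{sect2} we construct coordinates in which \eqref{einstein} becomes an elliptic system invariant under translations along the edge. We also record the Einstein equations for a metric of the form \eqref{fermi}.

In Section \ref{sect3} we prove a Liouville theorem for the linearized system, using the equations satisfied by the curvature tensor. A Schauder estimate follows by Simon's scaling method \cite{Si}.

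In Section \ref{sect4} we obtain analyticity along the edge by Angenent's parameter trick \cite{An}, localized as in \cite{EPS}. H\"older estimates up to an edge are also combined with majorants in the recent preprint \cite{Str} on singular strata. We then construct Fermi coordinates and derive the expansion by an iteration of the kind used in \cite{JMR,YZ}. A null structure in the equations excludes logarithms.

\section{Preliminaries}\label{sect2}

\subsection{Function Spaces and Changes of Coordinates}

We write $B_R=\{r^2+|y|^2<R^2\}$ and identify a symmetric two-tensor with its matrix in the frame \eqref{model}. The symbol $E$ stands for the collection of derivatives $e_\mu$, applied entry by entry. Constant matrices in $\cS$ are parallel for $g_\beta$. The distance of $g_\beta$ is comparable to the Euclidean distance.

For $x\notin\Sigma$ let $W_x$ be the $g_\beta$-ball about $x$ of radius $\min(1,\beta)\,r(x)/8$. The concentric ball $4W_x$ is Euclidean. For a fixed $\alpha\in(0,1)$ put
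$$\|v\|_{j,\delta}=\sup_x\ r(x)^{-\delta}\|v\|_{C^{j,\alpha}(W_x)},\qquad [v]=\|Ev\|_{1,\alpha-1}.$$
Here and below, norms on $W_x$ are computed in the rescaled metric $r(x)^{-2}g_\beta$. Integration along paths shows that a function with $|Ev|\leq r^{\alpha-1}$ extends across $\Sigma$ with $C^\alpha$ seminorm at most $C$. In particular,
\begin{equation}\label{vanish}
v|_\Sigma=0\quad\Longrightarrow\quad\|v\|_{2,\alpha}\leq C[v].
\end{equation}
Let $X$ be the space of symmetric two-tensors $k$ on $\R^n\setminus\Sigma$ with $[k]<\infty$ whose values on $\Sigma$ lie in $\cS$. Those supported in $\overline B_1$ form a Banach space $X_0$ with norm $[\,\cdot\,]$.

Near a given point of $\Sigma$, we write $v\in\cA^\delta$ if all derivatives of $v$ with respect to $r\p_r$, $\p_\theta$, $\p_y$, including $v$ itself, are $O(r^\delta)$.

All our coordinate changes have the form
\begin{equation}\label{change}
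\Psi(r,\theta,y)=(re^{\omega},\ \theta+\vartheta,\ y+v).
\end{equation}
Such a map pulls back the coframe $(dr,\beta r\,d\theta,dy)$ to
\begin{equation}\label{coframe}
\big(e^\omega(dr+r\,d\omega),\ \ e^\omega(\beta r\,d\theta+\beta r\,d\vartheta),\ \ dy+dv\big).
\end{equation}

\begin{lemm}\label{chart}
Let $\omega,\vartheta,v$ be continuous on $B_R$ and smooth off $\Sigma$. Suppose that $|\omega|$, $|\vartheta|$, $|v|/R$, $r|E\omega|$, $r|E\vartheta|$ and $|Ev|$ are bounded by a sufficiently small $\eta=\eta(n,\beta)$. Then $\Psi$ is injective, and its image contains $B_{R/2}$. Over that ball it is bi-Lipschitz, and it is a diffeomorphism off $\Sigma$.
\end{lemm}

\begin{proof}
By \eqref{coframe}, the matrix of $d\Psi$ in the frame \eqref{model} is $C\eta$-close to the identity. If $\Psi(x)=\Psi(x')$, then $|y-y'|\leq C\eta|x-x'|$. On $\Sigma$ this gives $x=x'$. Off $\Sigma$ we also have $|\log(r/r')|+|\theta-\theta'|\leq C\eta$, so $x'\in W_x$. On the rescaled ball $W_x$ the map is $C^1$-close to the identity, and again $x=x'$. Since $\Psi$ moves points by at most $C\eta R$, its image contains $B_{R/2}$ by degree theory. The bounds on $d\Psi$ and its inverse give the rest.
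\end{proof}

We use the following form of the De Giorgi--Nash--Morrey theory. The operators refer to $g_\beta$, which is a bounded measurable metric on $\R^n$.

\begin{lemm}\label{DG}
There is $\alpha_0=\alpha_0(n,\beta)\in(0,1)$ such that the following hold for $0<\mu<\alpha_0$.
\begin{itemize}
\item[(i)] Let $|\mathbf a-I|\leq\frac12$ and $|F|\leq r^{\mu-1}$. The solution $\omega\in W^{1,2}_0(B_R)$ of $\dv(\mathbf a\nabla\omega)=\dv F$ satisfies $\|\omega\|_{C^\mu(B_{R/2})}\leq C(n,\beta,\mu,R)$.
\item[(ii)] A harmonic function on $\R^n\setminus\Sigma$ which is $O(1+|x|^\mu)$ is constant.
\end{itemize}
\end{lemm}

\begin{proof}
Let $\alpha_0$ be a De Giorgi exponent for these operators. On every ball $B(\rho)$ of radius $\rho$ we have $\int|F|^2\leq C\rho^{n-2+2\mu}$. Comparison with solutions of the homogeneous equation on concentric balls gives
$$\int_{B(\rho')}|\nabla\omega|^2\leq C(\rho'/\rho)^{n-2+2\alpha_0}\int_{B(\rho)}|\nabla\omega|^2+C\rho^{n-2+2\mu}\qquad(\rho'<\rho).$$
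Iteration and Morrey's lemma prove (i); see \cite[Chapters 3 and 4]{HL}. In (ii), the function is a weak solution across $\Sigma$ because $\Sigma$ has zero capacity. Its oscillation on a fixed ball is therefore $O(R^{\mu-\alpha_0})$ as $R\to\infty$.
\end{proof}

From now on $g$ is as in Theorem \ref{main}. We fix $\alpha>0$ so that
\begin{equation}\label{alpha}
G\in C^{2\alpha},\qquad 2\alpha<\min(\alpha_0,1/\beta),\qquad \alpha\notin\Z+\beta^{-1}\Z .
\end{equation}

\subsection{Elliptic Coordinates Near the Edge}

We will make $\log r$ and $\theta$ harmonic. Harmonic tangential coordinates would in general have unbounded gradient when $\beta>1$, so for these we use a different operator. With $\nu=\nabla\theta/|\nabla\theta|$, and all operations taken in $g$, put
$$L_gv=\dv_g\big(\nabla v+(4\beta^2-1)\langle\nu,\nabla v\rangle\nu\big),\qquad
\tau(g)=\big(r\Delta_g\log r,\ r\Delta_g\theta,\ L_gy\big).$$
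The constant is chosen so that $L_{g_\beta}$ is the Laplacian of $g_{1/2}$. This becomes the Euclidean Laplacian on the double cover branched along $\Sigma$.

\begin{prop}\label{gauge}
Let $\epsilon>0$ and $x_0\in U\cap\Sigma$. After multiplying $g$ by a constant, there are coordinates centred at $x_0$ and defined on $B_3$, in which $\tau(g)=0$, $G|_\Sigma\in\cS$, and
\begin{equation}\label{small}
|\lambda|+\sup|G-I|+[G]\leq\epsilon,\qquad |E^jG|\leq C_jr^{\alpha-j}\quad(j\geq1).
\end{equation}
\end{prop}

\begin{proof}
By a linear change of coordinates and a dilation, we may assume that $x_0=0$ and that $|\lambda|+\|G-I\|_{C^{2\alpha}}\leq\eta$ on a large fixed ball, with $\eta$ as small as we wish. The ball will be shrunk a fixed number of times.

\emph{The normal coordinates.} Let $\mathbf a=\sqrt{\det G}\,G^{-1}$, so that $\sqrt{\det G}\,\Delta_g=\dv(\mathbf a\nabla\,\cdot\,)$ in terms of $g_\beta$. On $\Sigma$ we have $\mathbf a=\diag(c,c,*)$ for a function $c(y)$. The fields $c(y)r^{-1}e_1$ and $c(y)r^{-1}e_2$ are weakly divergence free off $\Sigma$. Hence, off $\Sigma$,
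$$\dv(\mathbf a\nabla\log r)=\dv\frac{(\mathbf a-c)e_1}{r},\qquad \dv(\mathbf a\nabla\theta)=\dv\frac{(\mathbf a-c)e_2}{\beta r}.$$
The fields on the right are $O(\eta r^{2\alpha-1})$. Lemma \ref{DG}(i) provides $\omega,\vartheta$, of size $C\eta$ in $C^{2\alpha}$, such that $\log r+\omega$ and $\theta+\vartheta$ are $g$-harmonic off $\Sigma$.

By the Schauder estimate on $2W_x$, the functions $rE\omega$ and $rE\vartheta$ have norm at most $C\eta\, r(x)^{2\alpha}$ in $C^{2\alpha}(W_x)$. They are therefore of size $C\eta$ in $C^{2\alpha}$ up to $\Sigma$, and they vanish on $\Sigma$. Apply Lemma \ref{chart} with $v=0$. By \eqref{coframe}, the matrix of $g$ in the new coordinates is $C\eta$-close to $I$ in $C^{2\alpha}$ and has values in $\cS$ on $\Sigma$.

\emph{The tangential coordinates.} In the orthonormal frame of $g_{1/2}$, the coefficient matrix of the divergence form operator $\sqrt{\det G}\,L_g$ is $C\eta$-close to $I$ in $C^{2\alpha}$ and belongs to $\cS$ on $\Sigma$. Lift the operator to the Euclidean double cover. Passing to the Cartesian frame conjugates this matrix by a rotation depending on $\theta$. The rotation fixes $\cS$. Also, a $C^{2\alpha}$ function vanishing on $\Sigma$ remains $C^{2\alpha}$ when multiplied by a smooth function of the angle. Thus the Cartesian coefficients are $C\eta$-close to $I$ in $C^{2\alpha}$.

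By \cite[Theorems 8.33 and 8.34]{GT}, the Dirichlet problem with boundary value $y$ has a solution $y+v$ with $\|v\|_{C^{1,2\alpha}}\leq C\eta$. By uniqueness $v$ is invariant under the covering involution. So it descends, and its normal gradient vanishes on $\Sigma$. Apply Lemma \ref{chart} with $\omega=\vartheta=0$, and translate $y$ to restore the centre. The functions $r$ and $\theta$ are unchanged, so now $\tau(g)=0$. As before, $\|G-I\|_{C^{2\alpha}}\leq C\eta$ and $G|_\Sigma\in\cS$.

\emph{Derivative bounds.} On the rescaled ball $4W_x$ the metric is $C^{2\alpha}$-close to Euclidean, and it is Einstein with bounded constant. It therefore has uniform interior bounds of every order in local harmonic coordinates \cite{DK}. The elliptic equations for $\log r$ and $\theta$, and then for $y$, give uniform bounds for the derivatives of our coordinates. So $\|G\|_{C^j(2W_x)}\leq C_j$ for all $j$. Since $|G-G(x)|\leq C\eta\,r(x)^{2\alpha}$ on $2W_x$, interpolation gives
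$$\|G-G(x)\|_{C^j(W_x)}\leq C_j\,\eta^{1/2}r(x)^\alpha .$$
This proves \eqref{small} for small $\eta$.
\end{proof}

The only nonzero bracket of the frame is $[e_1,e_2]=-r^{-1}e_2$. Consequently
\begin{equation}\label{structure}
\begin{aligned}
\Ric_g&=c_1(G)E^2G+c_2(G)(EG,EG)+r^{-1}c_3(G)EG+r^{-2}c_4(G),\\
\tau(g)&=c_5(G)EG+r^{-1}c_6(G),
\end{aligned}
\end{equation}
where the $c_i$ are analytic functions of the positive definite matrix $G$ alone. A constant $G\in\cS$ defines a flat metric with $\tau=0$. Hence $c_4$ and $c_6$ vanish on $\cS$.

\subsection{The Einstein Equation in Fermi Coordinates}

Suppose that $g$ has the form \eqref{fermi}. Regard $f$, $b$ and $h$ as a function, a vector field and a metric on $\Sigma$, depending on $r$ and $\theta$. In this subsection $d$, $\nabla$, $\Delta$, $\dv$, $\flat$ and norms refer to $h$. Put
$$D=r\p_r,\qquad \p=\beta^{-1}\p_\theta,\qquad \tilde\p=\p-t\Lie_b,$$
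$$P=\tfrac12h^{-1}Dh,\qquad Q=\tfrac1{2f}h^{-1}\tilde\p h,\qquad u=\tfrac1{2f}(D+2)b,\qquad \kappa=1+D\log f .$$

\begin{lemm}\label{equations}
Let $S_h$ be the scalar curvature of $h$. If $\Ric_g=\lambda g$, then
\begin{align}
DP+f^{-1}\tilde\p Q+(\kappa-1+\tr P)P+(\tr Q)Q&=t\big(\Ric_h-\lambda-f^{-1}\nabla^2f+2u\otimes u^\flat\big),\label{Ea}\\
f^{-1}D(D+1)f+(D-1)\tr P+\tr P^2&=-t(\lambda+2|u|^2),\label{Ed}\\
Du^\flat+(\tr P)u^\flat&=\dv Q-d\tr Q,\label{Ec}\\
f^{-1}\tilde\p u^\flat+(\tr Q)u^\flat&=d(\kappa+\tr P)+\kappa\,d\log f-f^{-1}\dv(fP),\label{Ee}
\end{align}
and
\begin{equation}\label{Eb}
2f^{-1}D(D+1)f=(\tr P)^2+(\tr Q)^2-\tr P^2-\tr Q^2-t\big(S_h+(2-m)\lambda+6|u|^2\big).
\end{equation}
\end{lemm}

\begin{proof}
Write $g=dr^2+g_r$ and $T=\frac12g_r^{-1}\p_rg_r$. The Einstein equation reads
\begin{equation}\label{GC}
\p_rT+(\tr T)T=\Ric_{g_r}-\lambda,\qquad \p_r\tr T+\tr T^2=-\lambda,\qquad \dv_{g_r}\big(T-(\tr T)I\big)=0 .
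\end{equation}
In $g_r$, the level sets of $\theta$ have unit normal $N=(rf)^{-1}(\p-tb)$, lapse proportional to $f$, and shape operator $Q/r$. The Gauss, Codazzi and Riccati equations for this foliation give
\begin{align*}
t\Ric_{g_r}^{\rm tan}&=t(\Ric_h-f^{-1}\nabla^2f)-f^{-1}\tilde\p Q-(\tr Q)Q,\\
r\Ric_{g_r}(N,\cdot)^{\rm tan}&=\dv Q-d\tr Q,\\
t\Ric_{g_r}(N,N)&=-f^{-1}\tilde\p\tr Q-\tr Q^2-tf^{-1}\Delta f .
\end{align*}
We also have
$$TN=\frac\kappa rN+u,\qquad T\p_{y^i}=u_iN+\frac1rP\p_{y^i},\qquad \p_rN=-\frac\kappa rN-2u,$$
and $D\kappa-\kappa+\kappa^2=f^{-1}D(D+1)f$. Applying the first equation of \eqref{GC} to $\p_{y^i}$ gives \eqref{Ea} and \eqref{Ec}. The second equation is \eqref{Ed}, and the $\p_{y^i}$ component of the third is \eqref{Ee}. The $(N,N)$ component of the first is
$$f^{-1}D(D+1)f+\kappa\tr P+f^{-1}\tilde\p\tr Q+\tr Q^2=-t(\lambda+2|u|^2+f^{-1}\Delta f).$$
Adding \eqref{Ed} to this and subtracting the trace of \eqref{Ea} gives \eqref{Eb}.
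\end{proof}

\section{The Linearized Problem}\label{sect3}

Throughout this section $\nabla$ and $\Delta$ are the connection and rough Laplacian of $g_\beta$. Let $\cP$ be the linearization of $(\Ric,\tau)$ at $g_\beta$. Let $Y$ be the Banach space of pairs with norm $\|\cdot\|_{0,\alpha-2}+\|\cdot\|_{1,\alpha-1}$. By \eqref{vanish} and \eqref{structure}, $\cP$ maps $X$ boundedly to $Y$ and annihilates constant matrices in $\cS$.

If $k=\Lie_Vg_\beta$, naturality of the Laplacian shows that the first two components of the linearization of $\tau$ are
\begin{equation}\label{puregauge}
-r\Delta(V\log r)\quad\text{and}\quad-r\Delta(V\theta).
\end{equation}
If also $V\theta=0$, the remaining components are $-L_{g_\beta}(Vy)$.

\begin{lemm}\label{interior}
For $k\in X$ we have $[k]\leq C\big(\|\cP k\|_Y+\sup r^{1-\alpha}|Ek|\big)$. If $\cP k=0$, then $|\nabla^jk|\leq C_jr^{\alpha-j}$ for all $j\geq1$.
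\end{lemm}

\begin{proof}
At a covector $\xi\neq0$, the kernel of the symbol of the linearized Ricci tensor consists of the tensors $\xi\otimes V+V\otimes\xi$. Suppose the symbol of the linearization of $\tau$ also annihilates such a tensor. Then \eqref{puregauge} shows that the normal part of $V$ is zero, and the ellipticity of $L_{g_\beta}$ gives $V=0$.

Thus, after its second component is differentiated once, $\cP$ is a second order system with injective symbol. Interior Schauder estimates hold for such systems. Apply them on the rescaled ball $2W_x$ to $k-k(x')$, where $x'$ is the projection of $x$ to $\Sigma$. On that ball $|k-k(x')|\leq Cr(x)^\alpha\sup r^{1-\alpha}|Ek|$, and $k(x')$ is parallel. Both claims follow.
\end{proof}

\subsection{A Liouville Theorem}

\begin{lemm}\label{flat}
If $k\in X$ and $\cP k=0$, then the linearized Riemann tensor $R$ of $k$ vanishes.
\end{lemm}

\begin{proof}
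Here $a,b,c$ denote normal indices and $i,j,p,q$ tangential ones. The background is flat and the linearized Ricci tensor is zero. So $R$ has the curvature symmetries, is trace free, and satisfies the second Bianchi identity. It follows that $R$ is divergence free and that $\Delta R=0$. The splitting into normal and tangential directions is parallel, so each block of $R$ is harmonic.

It suffices to treat the convolution of $k$ in $y$ with an arbitrary test function. After this convolution, every $y$-derivative of $k$ of positive order is bounded, and $y$-derivatives preserve the bounds of Lemma \ref{interior}. Each term in a component of $R$ is a second derivative of $k$ with the same four indices. Hence, together with all $y$-derivatives,
\begin{equation}\label{sizes}
R_{ijpq}=O(1),\qquad R_{iapq}=O(1+r^{\alpha-1}),\qquad R=O(r^{\alpha-2})\qquad(0<r<\infty).
\end{equation}

We first observe that \emph{a block of $R$ which is independent of $y$ is zero}. Take its components in the frame $e_1\pm\sqrt{-1}\,e_2$, $\p_{y^i}$. The $l$-th Fourier coefficient in $\theta$ of a component solves $(r\p_r)^2v=(s+l/\beta)^2v$ for some integer $s$. Since $\alpha\notin\Z+\beta^{-1}\Z$, no nonzero solution is $O(r^{\alpha-2})$ on all of $(0,\infty)$.

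We now eliminate the blocks in turn. The functions $R_{ijpq}$ are bounded and harmonic, and they tend to zero as $r\to\infty$. They vanish by Lemma \ref{DG}(ii).

The normal area form is parallel, so $R_{12pq}$ is also a harmonic function. The identity
\begin{equation}\label{div}
\sum_b\nabla_bR_{bapq}+\sum_i\p_iR_{iapq}=0
\end{equation}
and \eqref{sizes} show that its normal gradient is $O(r^{\alpha-1})$ for $r\leq1$. Thus $R_{12pq}$ is bounded, and it vanishes for the same reason.

Fix $(r,\theta)$ and consider the bounded one-form $\sum_iR_{iapq}\,dy^i$ on $\R^m$. It is coclosed by \eqref{div}. It is closed by the second Bianchi identity, because the block $R_{ijpq}$ vanishes. So it is constant in $y$, and the observation gives $R_{iapq}=0$. The trace condition $\sum_aR_{abaj}+\sum_iR_{ibij}=0$ then gives $R_{abcj}=0$, since the normal space has dimension two.

As the blocks $R_{pibj}$ and $R_{cabj}$ vanish, the one-form $\sum_iR_{iabj}\,dy^i$ is likewise closed and coclosed. Hence $R_{iabj}=0$. Finally $R_{1212}=0$ by the trace condition.
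\end{proof}

\begin{prop}\label{liouville}
If $k\in X$ and $\cP k=0$, then $k$ is a constant matrix.
\end{prop}

\begin{proof}
We may assume that $k(0)=0$. Pass to the universal cover of $\R^n\setminus\Sigma$, on which $(r\cos\beta\theta,r\sin\beta\theta,y)$ are local Euclidean coordinates. Lemma \ref{flat} is the Saint-Venant compatibility condition. Hence $k=\Lie_Vg_\beta$ for a vector field $V$ on the cover, and
$$2\nabla_\mu\nabla_\nu V_\rho=\nabla_\mu k_{\nu\rho}+\nabla_\nu k_{\mu\rho}-\nabla_\rho k_{\mu\nu}=O(r^{\alpha-1}).$$
On each convex wedge $\theta_1<\theta<\theta_2$, the Euclidean components of $V$ are therefore $C^{1,\alpha}$ up to $\Sigma$. Their one-jets on $\Sigma$ agree for overlapping wedges, and hence for all wedges. Since $k(0)=0$, we can subtract a Euclidean Killing field so that the one-jet of $V$ at the origin is zero.

The generator of the deck group acts in these coordinates as the rotation through $2\pi\beta$. It changes $V$ by a Killing field with zero one-jet at the origin, so it fixes $V$. Thus $V$ descends to $\R^n\setminus\Sigma$, and its values on $\Sigma$ are fixed by the rotation. As $\beta\notin\Z$, the normal part $V^\perp$ vanishes on $\Sigma$. From $|\nabla V|\leq C|x|^\alpha$ we obtain
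$$|V^\perp|\leq Cr|x|^\alpha,\qquad |V|\leq C|x|^{1+\alpha}.$$

The functions $V\log r$ and $V\theta$ are bounded by $C|x|^\alpha$, and they are harmonic by \eqref{puregauge}. By Lemma \ref{DG}(ii) they are constant, hence zero. It follows that $L_{g_\beta}(Vy)=0$. On the Euclidean double cover, $Vy$ extends to an entire harmonic function bounded by $C|x|^{1+\alpha}$. It is therefore affine with zero one-jet at the origin. So $V=0$ and $k=0$.
\end{proof}

\subsection{The Schauder Estimate}

\begin{prop}\label{schauder}
There is $C=C(n,\beta,\alpha)$ such that $[k]\leq C\|\cP k\|_Y$ for all $k\in X$.
\end{prop}

\begin{proof}
By Lemma \ref{interior} it is enough to bound $\sup r^{1-\alpha}|Ek|$. If no bound holds, there are $k_j\in X$ with $\sup r^{1-\alpha}|Ek_j|=1$ and $\|\cP k_j\|_Y\to0$. Both quantities are invariant under translations in $y$, under the scaling $k\mapsto\rho^{-\alpha}k(\rho\,\cdot)$, and under addition of a constant matrix in $\cS$. We may thus assume that $k_j(0)=0$ and that $|Ek_j|\geq\frac12$ somewhere on the circle $\{r=1,\ y=0\}$.

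By Lemma \ref{interior}, $[k_j]$ is bounded. A subsequence converges locally uniformly on $\R^n$, and locally in $C^2$ off $\Sigma$. The limit is a nonconstant element of $X$ annihilated by $\cP$. This contradicts Proposition \ref{liouville}.
\end{proof}

\section{Proof of the Main Theorem}\label{sect4}

The operator $\cP$ is overdetermined, so we begin with a version of the analytic implicit function theorem that does not require surjectivity.

\subsection{Analytic Dependence on a Parameter}

\begin{lemm}\label{ift}
Let $X_0$ and $Y$ be Banach spaces, and let $\cP:X_0\to Y$ be a bounded linear map with $\|\cP k\|\geq2c\|k\|$, where $c>0$. Let $\Phi(s,k)\in Y$ be analytic for $s\in\R^m$, $k\in X_0$ with $|s|,\|k\|<\rho$, and suppose that $\|\p_k\Phi-\cP\|\leq c$ there. Suppose that for every small $s$ we are given $k(s)$ with $\|k(s)\|<\rho$ and $\Phi(s,k(s))=0$, and that $k(0)=0$. Then $k(s)$ is analytic near $s=0$.
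\end{lemm}

\begin{proof}
Integration along segments gives
\begin{equation}\label{below}
c\|k-k'\|\leq\|\Phi(s,k)-\Phi(s,k')\| .
\end{equation}
In particular $k(s)=O(|s|)$. The operator $A=\p_k\Phi(0,0)$ has closed range, on which $\|A^{-1}\|\leq1/c$.

Suppose that $k(s)=p_j(s)+O(|s|^{j+1})$ for a polynomial $p_j$ of degree at most $j$ with $p_j(0)=0$. Then
$$\Phi(s,p_j(s))=-A\big(k(s)-p_j(s)\big)+O(|s|^{j+2}).$$
The left side is analytic and $O(|s|^{j+1})$. The identity shows that its homogeneous part $q$ of degree $j+1$ takes values in the closed range of $A$. With $p_{j+1}=p_j-A^{-1}q$ we get $k(s)=p_{j+1}(s)+O(|s|^{j+2})$.

We have constructed a formal power series $p$ with $Ap=Ap-\Phi(s,p)$. The right side has no term linear in $p$ and independent of $s$. So the coefficients of $p$ obey the usual recursion of the analytic implicit function theorem. Cauchy's majorant argument uses only this recursion and the bound on $A^{-1}$, and it shows that $p$ converges near $0$. Its sum solves $\Phi(s,p(s))=0$, and therefore equals $k(s)$ by \eqref{below}.
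\end{proof}

\subsection{Regularity Along the Edge}

\begin{prop}\label{tangential}
Take the coordinates of Proposition \ref{gauge}, with $\epsilon$ sufficiently small. Near the origin, $G|_\Sigma$ is real analytic and $G-G|_\Sigma\in\cA^\alpha$.
\end{prop}

\begin{proof}
Let $\chi$ be a smooth radial function supported in $B_1$ and equal to $1$ on $B_{1/2}$. For small $s\in\R^m$ put
$$\Psi_s(r,\theta,y)=(r,\theta,y+\chi s),\qquad e^s_\mu=e_\mu-\frac{e_\mu\chi}{1+s\cdot\p_y\chi}\;s\cdot\p_y .$$
Then $(e_\mu v)\circ\Psi_s=e^s_\mu(v\circ\Psi_s)$ for every function $v$. For $k\in X_0$, define $\Phi(s,k)$ by evaluating $(\Ric_g-\lambda g,\ \tau(g))$ on the matrix $G+k$ by means of \eqref{structure}, with each $e_\mu$ replaced by $e^s_\mu$. This expression vanishes outside $\overline B_1$, and we extend it by zero.

Functions on $B_2$ with $\sup|v|+[v]<\infty$ form a Banach algebra, and the operators $e_\mu^s$ depend analytically on $s$. The functions $c_4(G+k)$ and $c_6(G+k)$ vanish on $\Sigma$, so \eqref{vanish} applies to them. The term quadratic in first derivatives has weight $2\alpha-2\geq\alpha-2$. Hence $\Phi$ is an analytic map into $Y$ for $|s|,[k]<\rho$, when $\rho$ and $\epsilon$ are small. Differentiating \eqref{structure} term by term and using \eqref{small}, we get
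$$\|\p_k\Phi-\cP\|\leq C(\rho+\epsilon).$$

Put $k(s)=G\circ\Psi_s-G$, where the composition is taken entry by entry. Then $k(s)\in X_0$ and $[k(s)]\leq C\epsilon$. Since $r\circ\Psi_s=r$, composing the equations for $G$ with $\Psi_s$ gives $\Phi(s,k(s))=0$. Choose $\rho$ small, and then $\epsilon$ much smaller than $\rho$. By Proposition \ref{schauder} and Lemma \ref{ift}, $k(s)$ is analytic with values in $X_0$.

On $B_{1/2}$ we have $G+k(s)=G(r,\theta,y+s)$. So $G|_\Sigma$ is analytic, and every $y$-derivative of $G$ is $C^\alpha$. The function $v=r^{-\alpha}(G-G|_\Sigma)$ therefore has bounded derivatives of all orders in $y$. By \eqref{small} it also has bounded derivatives of all orders in $(\log r,\theta)$. To bound the mixed derivatives, multiply $v$ by a product cutoff on a box of fixed size in these variables. Plancherel's theorem and the inequality $|\xi|^j|\eta|^l\leq|\xi|^{j+l}+|\eta|^{j+l}$ bound all its Sobolev norms, uniformly in the box. Sobolev embedding gives $v\in\cA^0$.
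\end{proof}

\subsection{Construction of Fermi Coordinates}

Write $G|_\Sigma=\diag(a,a,\gamma)$. Replacing $r$ by $\sqrt{a(y)}\,r$, we obtain
$$G\in\diag(1,1,\gamma(y))+\cA^\alpha,$$
with $\gamma$ analytic. The condition $\tau=0$ is no longer needed.

\begin{lemm}\label{fermilemma}
After a further change of coordinates which is the identity on $\Sigma$, the metric has the form \eqref{fermi}, with $f-1$, $h-\gamma$ and $rb$ in $\cA^\alpha$.
\end{lemm}

\begin{proof}
The geodesic Hamiltonian is $H=\frac12G^{-1}(\pi,\pi)$, where $\pi=(p_r,\ p_\theta/(\beta r),\ p_y)$. For each $(\theta_0,y_0)$ we look for a trajectory, with parameter $\sigma>0$, of the form
$$r=\sigma(1+x_1),\quad\theta=\theta_0+x_2,\quad y=y_0+\sigma x_3,\qquad p_r=1+w_1,\quad p_\theta=\sigma w_2,\quad p_y=\sigma w_3 .$$
With $D=\sigma\p_\sigma$, Hamilton's equations become
\begin{align*}
(D+1)x_1&=w_1+*,& Dx_2&=\frac{w_2}{\beta^2(1+x_1)^2}+*,&(D+1)x_3&=*,\\
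Dw_1&=\frac{w_2^2}{\beta^2(1+x_1)^3}+*,&(D+1)w_2&=*,&(D+1)w_3&=* .
\end{align*}
Each $*$ is a function of $(\sigma,\theta_0,y_0,x,w)$. For small $(x,w)$ it is $O(\sigma^\alpha)$, together with all its derivatives in $\log\sigma$, $\theta_0$, $y_0$, $x$ and $w$.

The operators $D$ and $D+1$ are inverted on $\sigma^\alpha C^0([0,\sigma_0])$ by integration from $0$, with bounds independent of $\sigma_0$. The linear terms $w_1$ and $\beta^{-2}w_2$ enter in triangular form, so the whole linear part has such an inverse. On a ball of fixed radius in this space, the remaining terms have Lipschitz constant $O(\sigma_0^\alpha)$. For small $\sigma_0$ the contraction principle gives a solution which depends smoothly on $(\theta_0,y_0)$ in this norm. The equations then control all $D$-derivatives, so $x,w\in\cA^\alpha$.

The map $(\sigma,\theta_0,y_0)\mapsto(r,\theta,y)$ has the form \eqref{change}, with $\omega,\vartheta\in\cA^\alpha$ and $v\in\cA^{1+\alpha}$. By Lemma \ref{chart} it is a coordinate change on a small ball. By \eqref{coframe}, the new matrix of $g$ again lies in $\diag(1,1,\gamma)+\cA^\alpha$.

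Since $H\to\frac12$ as $\sigma\to0$, all these geodesics have unit speed. Hence $g(\p_\sigma,\p_{\theta_0})$ and $g(\p_\sigma,\p_{y_0^i})$ are independent of $\sigma$, as in the Gauss lemma. They tend to zero as $\sigma\to0$, so they vanish. Renaming the coordinates gives \eqref{fermi}.
\end{proof}

\subsection{The Expansion in the Normal Directions}

We use the notation of Lemma \ref{equations}, on a fixed set $\{0<r\leq r_0,\ |y|\leq r_0\}$. Let $\cR$ be the ring of functions that are polynomials in $z,\bar z,t$ with coefficients smooth in $y$. Let $\cR_+$ be the ideal generated by $z,\bar z,t$, and let $\cI$ be the ideal generated by $z\bar z$ and $t$. By \eqref{alpha}, $\cI\subset\cR_+\subset\cA^\alpha$. A monomial $M=z^p\bar z^qt^l$ satisfies
\begin{equation}\label{monomial}
DM=\Big(2l+\frac{p+q}\beta\Big)M,\qquad \p M=i\,\frac{p-q}\beta M,\qquad (D^2+\p^2)M=4\Big(l+\frac p\beta\Big)\Big(l+\frac q\beta\Big)M .
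\end{equation}
Thus $D$ is invertible on $\cR_+$, and $D^2+\p^2$ and $D(D+1)$ are invertible on $\cI$. For rational $\beta$, different monomials may define the same function. By \eqref{monomial}, however, the powers $z^p$ and $\bar z^p$ never coincide with another monomial.

\begin{lemm}\label{ode}
Let $\delta>0$ and $\delta\notin\beta^{-1}\Z$.
\begin{itemize}
\item[(i)] If $v\in\cA^0$ and $(D^2+\p^2)v\in\cI+\cA^\delta$, then $v\in\cR+\cA^\delta$.
\item[(ii)] If $v\in\cA^\alpha$ and $D(D+1)v\in\cI+\cA^\delta$, then $v\in\cI+\cA^\delta$.
\end{itemize}
\end{lemm}

\begin{proof}
After subtracting an element of $\cI$ from $v$, we may assume that the right side belongs to $\cA^\delta$. Part (ii) then follows by integrating twice from $r=0$.

For (i), the operator acts on the $j$-th Fourier mode as $(D-\mu)(D+\mu)$, where $\mu=|j|/\beta$. Invert $D+\mu$ by integration from $0$. Invert $D-\mu$ by integration from $0$ if $\mu<\delta$, and from $r_0$ if $\mu>\delta$. These inverses are bounded on $r^\delta L^\infty$, uniformly in $j$. Summing the modes gives a particular solution in $\cA^\delta$.

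The difference between $v$ and this solution is bounded and is annihilated by $D^2+\p^2$. So it has the form $\sum_jc_j(y)r^{|j|/\beta}e^{ij\theta}$, where $c_jr_0^{|j|/\beta}$ decreases rapidly in $j$, as do its $y$-derivatives. The terms with $|j|/\beta<\delta$ belong to $\cR$, and the sum of the others belongs to $\cA^\delta$.
\end{proof}

\begin{prop}\label{expansion}
For every $\delta\geq\alpha$,
\begin{equation}\label{H}
h\in\cR+\cA^\delta,\qquad f-1\in\cI+\cA^\delta,\qquad b\in\cR+\cA^{\delta-1}.
\end{equation}
\end{prop}

\begin{proof}
The case $\delta=\alpha$ is Lemma \ref{fermilemma}. Assume \eqref{H}, and choose $\delta'\in(\delta+\alpha/2,\delta+\alpha)$ outside $\beta^{-1}\Z\cup\{1\}$. It suffices to prove \eqref{H} for $\delta'$.

The space $\cR+\cA^\delta$ is a ring, stable under $D$, $\p$ and $\p_y$. By Taylor's formula it is also stable under composition with smooth functions. Hence
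$$P,\ Q\in\cR_++\cA^\delta,\qquad u\in\cR+\cA^{\delta-1},\qquad f^{-1}-1,\ \kappa-1\in\cI+\cA^\delta .$$
The subspace $\cJ=\cI+\cA^{\delta+\alpha}$ is an ideal of $\cR+\cA^\delta$, stable under the same derivatives. It contains three kinds of expressions.

First, it contains all terms of \eqref{Ea} and \eqref{Eb} with an explicit factor $t$, including those coming from $\tilde\p-\p$. Indeed these belong to $t\cR+\cA^{\delta+1}+\cA^{2\delta}$, the last summand arising from the terms quadratic in $u$.

Second, it contains the product $(\cI+\cA^\delta)(\cR_++\cA^\delta)$.

Third, it contains the null forms
\begin{equation}\label{null}
Dv\,Dw+\p v\,\p w,\qquad v,w\in\cR+\cA^\delta .
\end{equation}
To see this, note that the terms involving a remainder lie in $\cA^{\delta+\alpha}$. If $v$ and $w$ are monomials whose product is not in $\cI$, then both are powers of $z$ or both are powers of $\bar z$. In either case \eqref{null} is zero, by \eqref{monomial}.

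By the first two facts, we may compute modulo $\cJ$ in \eqref{Ea} by dropping the right side and setting $f=\kappa=1$ and $\tilde\p=\p$. What remains is $\frac12h^{-1}(D^2+\p^2)h$ plus a combination of null forms in the entries of $h$, with coefficients that are smooth functions of $h$. Modulo $\cJ$, the right side of \eqref{Eb} is also such a combination. Therefore
$$(D^2+\p^2)h\in\cJ,\qquad D(D+1)(f-1)\in\cJ .$$
Lemma \ref{ode} gives the assertions about $h$ and $f$ for $\delta'$.

Next, \eqref{Ec} gives $Du^\flat\in\cR_++\cA^{\delta'-1}$. If $\delta'<1$, integration from $r_0$ shows that $u^\flat\in\cA^{\delta'-1}$. If $\delta'>1$, integration from $0$ shows that
$$u^\flat\in u_0(\theta,y)+\cR_++\cA^{\delta'-1}$$
with $u_0$ smooth. Letting $r\to0$ in \eqref{Ee}, whose right side lies in $\cA^\alpha$, we get $\p u_0=0$. In both cases
$$(D+2)b=2fu\in\cR+\cA^{\delta'-1}.$$
The operator $D+2$ is invertible on $\cR$ and on $\cA^{\delta'-1}$, and it is injective on $\cA^{\alpha-1}$. Hence $b\in\cR+\cA^{\delta'-1}$.
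\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{expansion} gives complete asymptotic series for $f$, $b$ and $h$ in the monomials $z^p\bar z^qt^l$, with coefficients smooth in $y$. When several monomials define the same function, we use only one of them. By Borel's lemma, each series is the Taylor series at $z=t=0$ of a smooth function of $(y,z,t)$. The error lies in $\cA^\delta$ for every $\delta$. It is therefore a smooth function of $(y,z)$ vanishing to infinite order at $z=0$. This proves that $f$, $b$ and $h$ are smooth functions of $(y,z,t)$.

The series for $f-1$ involves only monomials in $\cI$, which gives \eqref{leading}. The metric $\gamma$ is analytic by Proposition \ref{tangential}. Finally, consider the coefficient of $z$ in \eqref{Ed}. Only the term $(D-1)\tr P$ contributes to it, and we obtain
$$\frac1{4\beta}\Big(\frac1\beta-1\Big)\tr_\gamma K=0 .$$
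Since $\beta\neq1$, it follows that $\tr_\gamma K=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $A_i=\beta^{-1}\gamma_{ij}b^j|_\Sigma$ and
$$\bar g=dr^2+\beta^2r^2(d\theta+A_idy^i)^2+\gamma_{ij}dy^idy^j .$$
In the local coordinates $(r\cos\beta\theta,r\sin\beta\theta,y)$ this metric is smooth up to $r=0$, so its curvature is bounded. By Theorem \ref{main}, the matrix of $g-\bar g$ lies in $\cA^\delta$ with $\delta=\min(2,1/\beta)$. Hence $|\Rm_g|=O(1+r^{\delta-2})$.

Now let $\beta<1$. Then $\delta>1$, which gives \eqref{AL}. If $\beta\leq\frac12$ or $K\equiv0$, we may take $\delta=2$, and the curvature is bounded. In general, in the notation of Lemma \ref{equations}, the tangential block of the radial curvature operator $-\p_rT-T^2$ is
$$-r^{-2}\big((D-1)P+P^2\big)+O(1)=-\frac{1-\beta}{2\beta^2}\,r^{1/\beta-2}\,\gamma^{-1}\re(e^{i\theta}K)+O(1).$$
This is unbounded when $\beta>\frac12$ and $K\not\equiv0$.
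\end{proof}

\end{document}
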